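\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\na}{\nabla}
\newcommand{\pl}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\Box$\medskip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\im}{Im}

\title{Complete Embedded Surfaces of Negative Curvature in a Ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
\begin{small}
{\bf Abstract}\quad We construct a complete real analytic surface of strictly negative Gaussian curvature which is properly embedded in the open unit ball of $\R^3$, or in any other convex domain. This settles the embedded case of Hadamard's problem. We deduce that every connected noncompact orientable surface, the plane included, has a complete embedding into the ball with negative curvature. The proof uses the normal form that the linearized curvature operator takes in asymptotic coordinates. It implies that a negatively curved surface bounded by concave asymptotic curves can be doubled across its boundary without creating flat points. A suitable surface with boundary is obtained by pasting model regions along an infinite tree.
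\end{small}
\end{quote}

\section{Introduction and main results}

Let $M$ be a connected surface without boundary, immersed in $\R^3$, with second fundamental form $\Pi$ and Gaussian curvature $\kappa$. It is {\it complete} if every divergent path in $M$ has infinite length. An {\it embedding} is an immersion which is a homeomorphism onto its image. It is {\it proper in} an open set $U$ if the image is a closed subset of $U$. We are concerned with surfaces for which
\begin{equation}\label{neg}
\kappa<0\quad\text{at every point of } M.
\end{equation}
Such a surface is never compact. Hadamard's problem, which goes back to \cite{Ha}, asks whether it can be complete and yet bounded.

Rozendorn \cite{Ro1} built a complete bounded surface from tubes arranged along an infinite tree. Its curvature is nonpositive but vanishes at isolated points, see also \cite{Ro2}. Nadirashvili \cite{Na} achieved (\ref{neg}) with a complete minimal disc immersed in a ball. Complete minimal surfaces can even be properly immersed in any convex domain \cite{MM}, with any noncompact orientable topology \cite{FMM}. However, a complete embedded minimal surface of finite topology is unbounded by a theorem of Colding and Minicozzi \cite{CM}, so Nadirashvili's disc is not embedded. Unbounded embedded surfaces with (\ref{neg}) and many topological types are given in \cite{CU}. Whether a complete surface with (\ref{neg}) can be {\it embedded} in a ball is one of the open problems collected in \cite{Gh}, and to our knowledge it has remained open. We answer it as follows.

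\begin{thm}\label{t1}
Let $U\subset\R^3$ be a nonempty open convex set, for example the open unit ball. There is a complete real analytic surface with $\kappa<0$ everywhere which is properly embedded in $U$. It is homeomorphic to the complement of a Cantor set in the sphere.
\end{thm}

If properness is not required, the topology can be prescribed.

\begin{thm}\label{t2}
Every connected noncompact orientable surface without boundary admits a complete real analytic embedding into the open unit ball of $\R^3$ with $\kappa<0$ everywhere.
\end{thm}

\begin{rem}
Theorem $\ref{t2}$ applies to the plane. Hence the theorem of $\cite{CM}$ has no analogue for negatively curved surfaces. We do not decide whether an example of finite topology can be proper in the ball.
\end{rem}

{\bf Characteristic sheets}\quad Our construction shares an operator with Yao's treatment of the linear strain equation on a negatively curved surface \cite{Yao}. That equation reduces to a scalar one with principal part $\langle D^2w,Q^*\Pi\rangle$, where $Q$ is rotation by a right angle. In asymptotic coordinates this operator is a multiple of $w_{x_1x_2}$ up to first order terms \cite[Proposition 4.1]{Yao}. Yao solves the resulting equation on a few model regions and pastes the solutions over a noncharacteristic region.

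The same operator is the linear term in the change of curvature caused by a displacement $w$. As it contains no $w_{x_2x_2}$, it is only mildly singular on $w=\sqrt{x_2}$. We shall use this to join the two displaced surfaces given by $\pm w$ along the asymptotic curve $x_2=0$. We also work with model regions and pasting, but our regions are bounded by characteristics.

A {\it sheet} is a connected smooth embedded surface $S\subset\R^3$ with boundary whose tangent planes are never vertical. Its projection to the horizontal plane, with coordinates $(\xi,\eta)$, is an immersion which need not be injective. We write $u$ for the height function of $S$, and $\na$, $\na^2$ for the gradient and Hessian in the flat metric pulled back from the plane. Along $\pl S$, let $\tau$ and $\nu$ be the unit tangent and the outward unit normal in this metric. Define the curvature $k$ by $\tau'=k\nu$, where the prime denotes the derivative in arc length.

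\begin{dfn}
A sheet $S$ is characteristic if
\begin{equation}\label{char}
\det\na^2u<0\quad\text{on } S,\qquad \na^2u(\tau,\tau)=0\quad\text{and}\quad k\ge0\quad\text{on }\pl S.
\end{equation}
\end{dfn}

In words, $S$ has negative curvature and its boundary consists of concave asymptotic curves. We give two examples.

(i)\quad Let $d(\xi)$ be smooth, positive and convex, and let $b'=d^{-2}$. The graph of $u=\eta\, b(\xi)$ over $|\eta|\le d(\xi)$ is characteristic.

(ii)\quad Let $g$ be a smooth odd function with $g'>0$ and $g(1)=1$. Suppose that $g$ is concave but not affine on $[0,1]$, and affine near $0$ and near $1$. Let $f''=(g')^2$ with $f(0)=f'(0)=0$, and put
\begin{equation}\label{X}
u=f(\xi)-f(\eta)\quad\text{on}\quad X=\{\,|g(\xi)|+|g(\eta)|\le1\,\}.
\end{equation}
The functions $x_{1,2}=g(\xi)\pm g(\eta)$ are asymptotic coordinates, in which $X$ is the square $[-1,1]^2$. The graph of $u$, with its four corners removed, is characteristic.

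\begin{thm}\label{t3}
Let $S$ be a characteristic sheet with nonempty boundary which is a closed subset of an open set $U\subset\R^3$. Suppose that every component of $\{k=0\}\subset\pl S$ is compact. Let $\eps$ be a positive continuous function on $S$. Then there are a smooth surface $\Sigma$ with $\kappa<0$, properly embedded in $U$, and a homeomorphism from the double of $S$ onto $\Sigma$ which moves each point by less than $\eps$.
\end{thm}

\begin{rem}
If a compact surface with $\kappa<0$ is bounded by noncharacteristic curves, then its asymptotic line fields are transverse to the boundary, and its Euler characteristic is zero. So $(\ref{neg})$ cannot hold on a junction of three or more tubes with strictly convex cross sections. The tubes in our construction are doubles of corrugated strips, and this obstruction does not apply to them.
\end{rem}

Several ideas come from earlier work. The infinite tree is Rozendorn's. Gaining length by tangential steps $h_n$ with $\sum h_n=\infty$ and $\sum h_n^2<\infty$ is the device used in \cite{Na}. Khovanskii and Novikov \cite{KN} thickened ruled strips like (i) into negatively curved surfaces, and (ii) is modelled on Vaigant's surface with four horns, see \cite{Ro2}. Stacking the sheets of a covering by means of an ordered group is due to Farrell \cite{Fa}.

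The remaining sections have the following contents.

Section 2 applies the normal form near a characteristic boundary and constructs the double (Propositions \ref{p21} and \ref{p22}).

Section 3 solves (\ref{char}) on two model regions, a wedge and a region in which one corner is split into two (Proposition \ref{p31}).

Section 4 pastes these solutions together inside an increasing sequence of convex bodies (Theorem \ref{t41}).

Section 5 deduces Theorems \ref{t1}--\ref{t3}.

\section{Curvature Equations near Characteristic Boundaries}

Let $S$ be a sheet and $w$ a function on it. Moving each point vertically by $\pm w$ gives a surface whose curvature has the sign of
\begin{equation}\label{det}
\det\na^2(u\pm w)=\det\na^2u\pm\LL w+\det\na^2w,
\end{equation}
where
$$\LL w=\langle\na^2w,Q^*\na^2u\rangle=u_{\eta\eta}w_{\xi\xi}-2u_{\xi\eta}w_{\xi\eta}+u_{\xi\xi}w_{\eta\eta}.$$
In arbitrary coordinates $(x_1,x_2)$, $\LL w$ is a positive multiple of $u_{;22}w_{;11}-2u_{;12}w_{;12}+u_{;11}w_{;22}$, where semicolons denote covariant derivatives in the flat metric. If $\det\na^2u<0$, there are local asymptotic coordinates, that is, coordinates with $u_{;11}=u_{;22}=0$. In them
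\begin{equation}\label{normal}
\LL w=b_0w_{x_1x_2}+b_1w_{x_1}+b_2w_{x_2}
\end{equation}
with smooth coefficients. This is the version for graphs of \cite[Proposition 4.1]{Yao}.

The condition $\na^2u(\tau,\tau)=0$ is linear in $u$. The next lemma corrects errors in it. We denote an arc in a sheet and its plane projection by the same letter.

\begin{lem}\label{l21}
Let $\gamma:[0,1]\to S$ be a smooth embedded arc, lying in $\pl S$ or in the interior of $S$, whose projection is not straight. Let $J\subset(0,1)$ be compact. For every smooth $g$ supported in $J$ there is a smooth function $v$ on $S$ with
$$\na^2v(\gamma',\gamma')=g\quad\text{along }\gamma,$$
supported in an arbitrarily thin normal neighborhood of a compact part of $\gamma((0,1))$. Moreover, if $\gamma$ is an interior arc, $\gamma_\delta\to\gamma$ and $g_\delta\to0$ in $C^\infty$, and each $g_\delta$ is supported in $J$, then the solutions can be chosen so that $v_\delta\to0$ in $C^\infty$.
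\end{lem}

{\bf Proof.}\quad We first construct the gradient $G$ and the values $v_0$ of $v$ along $\gamma$. For $\mu\in C_0^\infty(0,1)$ define them by
$$G'=g\frac{\gamma'}{|\gamma'|^2}+\mu\,Q\gamma',\qquad v_0'=\langle G,\gamma'\rangle,\qquad G(0)=0,\quad v_0(0)=0.$$
Integration by parts shows that $G$ and $v_0$ vanish near $1$ if
\begin{equation}\label{mom}
\int_0^1G'=0,\qquad\int_0^1\langle G',\gamma\rangle=0.
\end{equation}
These conditions prescribe the integrals of $\mu$ against three functions: the two components of $Q\gamma'$, and $\langle Q\gamma',\gamma\rangle$.

The three functions are linearly independent. Indeed, suppose that $\langle Q\gamma',e+c\gamma\rangle\equiv0$ with $e\in\R^2$ and $c\in\R$. Differentiation gives $\langle Q\gamma'',e+c\gamma\rangle\equiv0$. Thus $e+c\gamma=0$ on an interval where the curvature is nonzero, so $c=0$ and $e=0$. Consequently (\ref{mom}) is uniquely solvable for $\mu$ in a suitable three-dimensional subspace of $C_0^\infty(0,1)$. The same subspace works for all nearby arcs.

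Let $\nu$ be a unit normal of $\gamma$ and let $\chi$ be a cutoff function with small support, equal to $1$ near $0$. Set
$$v(\gamma+r\nu)=\chi(r)\big(v_0+r\langle G,\nu\rangle\big)$$
and extend $v$ by zero. Then $\na v=G$ along $\gamma$, and hence $\na^2v(\gamma',\gamma')=\langle G',\gamma'\rangle=g$. The construction is linear in $g$ and continuous in $(\gamma,g)$, which gives the last assertion.\qed

\begin{pro}\label{p21}
Under the assumptions of Theorem $\ref{t3}$, there is a diffeomorphism, moving each point by less than $\eps$, from $S$ onto a characteristic sheet which is closed in $U$ and has $k>0$ on its whole boundary.
\end{pro}

{\bf Proof.}\quad Extend $S$ by a thin outer collar to an embedded surface on which still $\det\na^2u<0$. By assumption, a locally finite set of points with $k>0$ divides $\pl S$ into compact arcs. Let $\gamma$ be one of them, parametrized by arc length $\sigma$.

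The set $Z=\{k=0\}$ is a compact subset of the interior of this arc. Choose $f$ with compact support in that interior and equal to $\sigma^2$ near $Z$. The curve $\gamma_\delta=\gamma+\delta f\nu$ has curvature
$$k+\delta(f''+k^2f)+O(\delta^2),$$
which is positive everywhere for small $\delta>0$. The functions $g_\delta=-\na^2u(\gamma_\delta',\gamma_\delta')$ are supported in the support of $f$ and tend to $0$ in $C^\infty$. Lemma \ref{l21} gives $v_\delta\to0$ such that $\gamma_\delta$ is an asymptotic curve for $u+v_\delta$.

Replace the boundary arc $\gamma$ by $\gamma_\delta$, and $u$ by $u+v_\delta$. The changes made for the different arcs have disjoint, locally finite, compact supports. If each $\delta$ is small enough, the resulting surface is embedded, closed in $U$, negatively curved, and as close to $S$ as required.\qed

\begin{pro}\label{p22}
Theorem $\ref{t3}$ holds if $k>0$ on $\pl S$.
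\end{pro}

{\bf Proof.}\quad Let $\rho:S\to[0,1]$ be smooth and positive in the interior, with $\rho=0$ and $\na\rho\ne0$ on $\pl S$. Differentiating $\rho=0$ twice along the boundary gives
\begin{equation}\label{rho}
\na^2\rho(\tau,\tau)=k|\na\rho|>0\quad\text{on }\pl S.
\end{equation}
Let $\theta_0\le1$ be a positive continuous function on $S$, to be taken sufficiently small. There is a smooth $\theta>0$ with $\theta,|\na\theta|,|\na^2\theta|\le\theta_0$, namely a locally finite sum of small multiples of bump functions. Put
$$w=\theta^5\sqrt\rho,\qquad \Sigma=\{\,q\pm w(q)e_3\,|\,q\in S\,\},$$
where $e_3$ is the vertical unit vector.

The sheet $S$ is closed in $U$ and transverse to $e_3$. So for small $\theta_0$ the map $(q,r)\mapsto q+re_3$ embeds $\{|r|\le\theta_0(q)\}$ properly in $U$. Thus $\Sigma$ is a copy of the double of $S$, closed in $U$ and as close to $S$ as required. It remains to check smoothness and the sign of the curvature. Below, all constants are locally uniform on $S$ and independent of $\theta$.

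{\bf Step 1.}\quad Where $\rho\ge\theta^3$ we have
$$|\na^2w|\le C(\theta^5\rho^{-3/2}+\theta^4\rho^{-1/2}+\theta^3)\le C\theta^{1/2}.$$
Hence $\det\na^2(u\pm w)<0$ there if $\theta_0$ is small.

{\bf Step 2.}\quad The set $0<\rho\le\theta^3$ lies in a thin collar of $\pl S$. Extend the frame to it by $\nu=-\na\rho/|\na\rho|$ and $\tau\perp\nu$. With $\lambda=\theta^5/\rho$, differentiation gives
\begin{align*}
\na^2w(\nu,\nu)&=-\lambda\rho^{-1/2}\big(\tfrac14|\na\rho|^2+O(\theta)\big),\\
\na^2w(\tau,\tau)&=\lambda\rho^{1/2}\big(\tfrac12\na^2\rho(\tau,\tau)+O(\theta)\big),\\
\na^2w(\tau,\nu)&=O(\theta^4\rho^{-1/2})=\lambda\,O(\theta^{1/2}).
\end{align*}
By (\ref{rho}), $\det\na^2w\le-c\lambda^2$ with $c>0$.

Since $\pl S$ is an asymptotic curve, there are local asymptotic coordinates in which $\rho$ is $x_2$ times a smooth positive function. Each of $w_{x_1}$, $w_{x_2}$ and $w_{x_1x_2}$ involves at most one derivative of $\sqrt{x_2}$, and is therefore $O(\theta^4\rho^{-1/2})$. The normal form (\ref{normal}) yields $|\LL w|\le C\theta^{1/2}\lambda$. From (\ref{det}) we obtain, for small $\theta_0$,
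$$\det\na^2(u\pm w)\le-c(1+\lambda^2)+C\theta^{1/2}\lambda<0.$$

{\bf Step 3.}\quad Near a point of $\pl S$, extend $u$ and $\tilde\rho=\theta^{10}\rho$ smoothly across the boundary. With $z$ the vertical coordinate, $\Sigma$ is locally the zero set of $F=(z-u)^2-\tilde\rho$. On $\pl S$ we have $dF=-d\tilde\rho\ne0$, so $\Sigma$ is smooth. Its tangent plane there is spanned by $e_3$ and $(\tau,\pl_\tau u)$. In this basis the Hessian $2(dz-du)^2-\na^2\tilde\rho$ of $F$ is diagonal. Its entries are $2$ and $-k|\na\tilde\rho|$, by (\ref{rho}) applied to $\tilde\rho$. Hence $\kappa<0$ at these points as well.\qed

\section{Model Regions for Characteristic Sheets}

We use the projective chart
\begin{equation}\label{chart}
t=\frac1\eta,\qquad s=\frac\xi\eta,\qquad \zeta=tu\qquad(\eta>0).
\end{equation}
It maps the wedge $W=\{|\xi|\le\eta\}$, without its vertex, onto the half strip $t>0$, $|s|\le1$. The chain rule shows that the Hessian of $\zeta$ in $(t,s)$ is $t$ times the pullback of $\na^2u$. So the first two conditions in (\ref{char}) can be checked on $\zeta$. Affine functions $u$ correspond to affine functions $\zeta$.

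\subsection{Wedges}

Put $l_1=\eta+\xi$ and $l_2=\eta-\xi$, and let $r$ be the distance to the vertex of $W$.

\begin{dfn}\label{dtip}
Let $m\in\{1,2\}$. A function $u$, defined near the vertex of $W$ and smooth away from it, has a tip of order $m$ if $u=a+P+R$, where $a$ is affine,
$$P=\alpha l_1l_2,\quad\alpha\ne0\quad(m=1),\qquad P=l_1l_2(\alpha l_1-\beta l_2),\quad\alpha\beta>0\quad(m=2),$$
$R=0$ on $\pl W$, and $\na^jR=o(r^{m+1-j})$ as $r\to0$ for $j=0,1,2$.
\end{dfn}

Every wedge of angle less than $\pi$ has the form $W$ in suitable affine coordinates, and the definition does not depend on their choice. In the coordinates $(l_1,l_2)$ the Hessian determinant of $P$ is $-\alpha^2$ if $m=1$, and $-4(\alpha^2l_1^2-\alpha\beta l_1l_2+\beta^2l_2^2)$ if $m=2$. Thus
\begin{equation}\label{detP}
\det\na^2P\le-cr^{2m-2},\qquad c>0.
\end{equation}
The standard tips are
\begin{equation}\label{Pm}
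P_m=\xi^{m-1}(\eta^2-\xi^2),\qquad tP_m=t^{-m}\psi_m(s),\qquad\psi_m(s)=s^{m-1}(1-s^2).
\end{equation}
On $[-1,1]$ we have
\begin{equation}\label{psi}
\psi_m\psi_m''<0\quad\text{where }\psi_m\ne0,\qquad|\psi_m'|\ge1\quad\text{where }\psi_m=0.
\end{equation}

\begin{lem}\label{l31}
Let $u$ have a tip of order $m$. It can be changed in an arbitrarily small neighborhood of the vertex so that it equals $a+P_m$ or $a-P_m$ near the vertex. In this neighborhood the new function equals $a$ on $\pl W$, has $\det\na^2u<0$ away from the vertex, and satisfies $|u-a|\le Cr^2$ with $C$ independent of the neighborhood.
\end{lem}

{\bf Proof.}\quad Let $\pm$ be the sign of $\alpha$. All convex combinations of $P$ and $\pm P_m$ have the form in Definition \ref{dtip}, so they satisfy (\ref{detP}) with a common $c$. Let $\chi_0:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\chi=\chi_0(\log r/\log\delta)$, so that $r^j|\na^j\chi|\le C/|\log\delta|$ for $j=1,2$. The function
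$$a+(1-\chi)(P+R)\pm\chi P_m$$
agrees with $u$ for $r\ge\delta$. For $r\le\delta$ its Hessian is $(1-\chi)\na^2P\pm\chi\na^2P_m+o(1)r^{m-1}$, uniformly as $\delta\to0$. It has all the stated properties when $\delta$ is small.\qed

\subsection{The region $Y$}

The second model replaces the vertex of $W$ by two corners, at prescribed points on either side of it.

\begin{pro}\label{p31}
Let $m\in\{1,2\}$ and $p_\pm=(\xi_\pm,0)$ with $\xi_-<0<\xi_+$. There are a closed region $Y$, homeomorphic to a half plane, and a function $u_Y$ on it with the following properties.

$(i)$ $Y\subset\{\eta\ge0,\ \xi_--\eta\le\xi\le\xi_++\eta\}$ and $Y\cap\{\eta=0\}=\{p_-,p_+\}$. For large $\eta$, $Y$ coincides with $W$.

$(ii)$ Near $p_\pm$ the region is a wedge of angle less than $\pi$. The three components of $\pl Y\setminus\{p_-,p_+\}$ are smooth. Each has $k\ge0$ and contains a point with $k>0$.

$(iii)$ Away from $p_\pm$, the function $u_Y$ is smooth and satisfies $(\ref{char})$. It has a tip of order $m$ at $p_-$ and a tip of order $2$ at $p_+$, and $u_Y(p_\pm)=0$.

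$(iv)$ For large $\eta$ we have $u_Y=P_m+c_0\,\xi/\eta+a_0$, where $c_0$ is a constant and $a_0$ is affine.
\end{pro}

{\bf Proof.}\quad{\bf Step 1.}\quad Put $\vartheta_j=j\pi/(j+1)$, so that $\vartheta_1=90^\circ$ and $\vartheta_2=120^\circ$. All the assertions are affinely invariant, so we may measure angles and take Hessians in the complex coordinate $z=\xi+i\eta\cot(\vartheta_m/2)$. The edges of $W$ then have directions $90^\circ\pm\vartheta_m/2$.

From $p_-$ draw the rays of directions $10^\circ$ and $10^\circ+\vartheta_m$. From $p_+$ draw the rays of directions $170^\circ$ and $50^\circ$. The two inner rays meet above the segment $[p_-,p_+]$. The two outer rays are steeper than the corresponding edges of $W$, and so they meet those edges. We obtain a broken line which comes in along the left edge of $W$, passes through $p_-$ and $p_+$, and leaves along the right edge.

This line is the graph of a function of $\xi$ which is concave on each of $(-\infty,\xi_-]$, $[\xi_-,\xi_+]$ and $[\xi_+,\infty)$, with one break inside each interval. Smooth these three breaks, preserving concavity, and let $Y$ be the closed region above the graph. Then (i) and (ii) hold. The angles of $Y$ at $p_-$ and $p_+$ are $\vartheta_m$ and $\vartheta_2$.

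{\bf Step 2.}\quad Let $f$ map the interior of $Y$ conformally onto the upper half plane. It extends to a homeomorphism of the closures in the Riemann sphere, and it is smooth with $f'\ne0$ up to the smooth boundary arcs \cite[Chapters 2 and 3]{Po}. Normalize it by $f(p_-)=0$, $f(p_+)=1$ and $f(\infty)=\infty$. Define a holomorphic function $F$ and a real function $u$ by
$$F''=f^{m-2}(f')^2,\qquad u=\im F.$$
This amounts to prescribing the asymptotic coordinates of $u$: if $x_1+ix_2=\frac2mf^{m/2}$, then $\na^2u=2\,dx_1dx_2$. Away from the corners, $\det\na^2u=-|F''|^2<0$. On the boundary both $f$ and $f'\tau$ are real, so $\na^2u(\tau,\tau)=\im(F''\tau^2)=0$.

{\bf Step 3.}\quad Consider the corner $p_-$ with $j=m$, or the corner $p_+$ with $j=2$. Translate and rotate $z$ to a coordinate $\omega$ in which the corner is $0\le\arg\omega\le\vartheta_j$, and put $\sigma=\omega^{(j+1)/j}$. By Schwarz reflection, $f$ is a holomorphic function of $\sigma$ near $0$, with nonzero derivative and real coefficients. Therefore
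$$F_{\omega\omega}=\omega^{-2}\sigma^jh(\sigma)=\omega^{j-1}h(\sigma),$$
where $h$ is holomorphic with real coefficients and $h(0)\ne0$. Integrate twice. Up to an affine function, $u$ is a nonzero multiple of $\im\omega^{j+1}$ plus terms of higher order which vanish on both edges. This is a tip of order $j$.

{\bf Step 4.}\quad At infinity, rotate $z$ to a coordinate $\omega$ in which $W$ is $0\le\arg\omega\le\vartheta_m$, and put $\sigma=\omega^{-(m+1)/m}$. Reflection applied to $1/f$ gives
$$F_{\omega\omega}=\omega^{-2}\sigma^{-m}h(\sigma)$$
with $h$ as before. Integrate the series twice. The power $\omega^{-1}$ does not occur in it, and the power $\omega^{-2}$ produces a real multiple of $\log\omega$. Hence $u$ is the sum of an affine function, a nonzero multiple of $\im\omega^{m+1}$, a multiple of $\arg\omega$, and terms of lower growth than $r^{m+1}$ which vanish on $\pl W$.

Now $\im\omega^{m+1}$ is a multiple of $P_m$, because the two polynomials have the same zero lines. Also, $\arg\omega$ differs from an affine function of $\xi/\eta$ by a function which is homogeneous of degree zero and vanishes on $\pl W$. After dividing $u$ by a constant, we have for large $r$
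$$u=P_m+c_0\,\xi/\eta+a_0+R,\qquad R|_{\pl W}=0,\qquad\na^jR=o(r^{m+1-j})\quad(j=0,1,2).$$
Replace $R$ by $\chi(r/r_0)R$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The edges of $W$ are straight and the values on them are unchanged, so the boundary condition is kept. By (\ref{detP}) the determinant stays negative if $r_0$ is large. Finally, subtract an affine function to make the values at $p_\pm$ zero.\qed

\section{Characteristic Sheets in Convex Domains}

By a {\it body} we mean a compact strictly convex set with nonempty interior and smooth boundary. Let $U\subset\R^3$ be nonempty, open and convex. We fix bodies $C_n$, $n\ge0$, with $C_0$ a ball and
\begin{equation}\label{bodies}
C_n\subset\inte C_{n+1},\qquad\bigcup_nC_n=U,\qquad\sum_nh_n=\infty.
\end{equation}
Here $h_n>0$ is the least length of a segment which is tangent to $\pl C_n$ at one end and has its other end on $\pl C_{n+1}$.

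For the unit ball one can take concentric balls whose radii satisfy $r_{n+1}^2-r_n^2=(n+2)^{-2}$ and $r_n\to1$. In general, take a smooth proper function $\phi:U\to[0,\infty)$ with positive definite Hessian. For each integer $j>\min\phi$, let $M_j$ bound its Hessian on $\{\phi\le j+1\}$, and divide $[j,j+1]$ into $N_j\ge M_j$ equal parts. Let $C_1,C_2,\dots$ be the sublevel sets at the division points, and let $C_0$ be a small ball inside $C_1$. By Taylor's formula, the $N_j$ values of $h_n$ belonging to $[j,j+1]$ are each at least $(2/(M_jN_j))^{1/2}$. Their sum is at least $1$, which proves (\ref{bodies}).

Put $\eps_n=\frac14\min\{h_{n-1},h_n\}$, with $h_{-1}=h_0$. The aim of this section is the following result.

\begin{thm}\label{t41}
There are a characteristic sheet $S$, closed in $U$, and sets $\mathcal P_n\subset\pl C_n$ of $2^{n+2}$ points, with the following properties.

$(i)$ Each $p\in\mathcal P_n$ has two successors $p_\pm\in\mathcal P_{n+1}$, with $|p_\pm-p|\ge h_n$. Each point of $\mathcal P_{n+1}$ is a successor of exactly one point.

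$(ii)$ For $p\in\mathcal P_n$ there is an arc $c_p\subset S$ with ends on $\pl S$, all of whose points are at distance less than $\eps_n$ from $p$. These arcs are disjoint and cut $S$ into a locally finite family of compact discs. One disc is adjacent to the four arcs $c_p$, $p\in\mathcal P_0$. For each $p$ there is one disc adjacent to exactly $c_p$, $c_{p_-}$ and $c_{p_+}$, and there are no other discs.

$(iii)$ Every component of $\{k=0\}\subset\pl S$ is compact.
\end{thm}

The proof is given after Lemma \ref{l42}. The finite stages of the construction have corners, and we need some terminology for them.

\begin{dfn}
Let $C$ be a body. Let $S$ be a compact set which is a sheet away from finitely many points, called corners. Suppose that near each corner it is a graph over a plane wedge of angle less than $\pi$, with $u=a+O(r^2)$ for an affine function $a$ and with $u=a$ on both edges.

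We say that $S$ is inscribed in $C$ if its corners lie on $\pl C$ and all its other points lie in $\inte C$. It is admissible for $C$ if, in addition, $(\ref{char})$ holds away from the corners, each corner is a tip of order $1$ or $2$, and each boundary arc between consecutive corners contains a point with $k>0$.
\end{dfn}

The graph of $a$ is the tangent plane at the corner. If $S$ is inscribed in $C$, the two edges at a corner are segments entering $\inte C$. Hence every direction of the tangent wedge points strictly into $C$.

\begin{lem}\label{l41}
Let $S$ be inscribed in $C$, and let $\mathcal P$ be its set of corners. There is $\delta>0$ such that, for every continuous $v$ on $S$ with $|v|\le\delta\dist(\cdot,\mathcal P)$, the map $q\mapsto q+v(q)e_3$ is injective and sends $S\setminus\mathcal P$ into $\inte C$.
\end{lem}

{\bf Proof.}\quad The projection of the compact set $S$ is locally injective. So there is a positive lower bound for the difference in height of two distinct points with the same projection. This gives injectivity. Transversality of the tangent wedges and compactness give $\dist(q,\pl C)\ge c\dist(q,\mathcal P)$ on $S$ with $c>0$, which gives the second assertion.\qed

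\begin{lem}\label{l42}
Let $C\subset\inte C'$ be bodies, let $S$ be admissible for $C$, and let $\eps>0$. Let $V$ be an open subset of $S$ which contains, for each corner, boundary arcs running from that corner in both directions to points with $k>0$. Then a set $S'$ admissible for $C'$ can be obtained by the following operations.

$(a)$ At each corner $p$, a triangle in $V$ is cut off along an arc $c_p$. The height of the remaining part is changed only in $V$, and by less than $\eps$.

$(b)$ A compact disc $Y_p$ is attached along each $c_p$. It contains two corners $p_\pm$ of $S'$, which are the ends of a chord of $C'$ tangent to $\pl C$ at $p$.

Moreover, in $S'$ the arc $c_p$ lies within $\eps$ of $p$, and $Y_p$ lies within $\eps$ of the chord. Each of the three arcs into which $p_\pm$ divide $\pl Y_p\setminus c_p$ contains a point with $k>0$.
\end{lem}

{\bf Proof.}\quad We begin with an extension procedure. Let $e$ be a function on the wedge at a corner $p$, smooth away from $p$ and affine along each open edge. Multiply it by a cutoff function $\chi$, supported in the wedge and in $V$, and equal to $1$ near a small closed triangle $\Delta$ with vertex $p$. The error $\na^2(\chi e)(\tau,\tau)$ has compact support on the two edges, away from $\Delta$. Remove it by Lemma \ref{l21}, applied to the two boundary arcs in $V$ which run from $\Delta$ to points with $k>0$. We obtain a function $\hat e$, smooth on $S\setminus\{p\}$ and supported in $V$, with
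\begin{equation}\label{ext}
\hat e=e\ \text{ near }\Delta,\qquad\na^2\hat e(\tau,\tau)=0\ \text{ on }\pl S.
\end{equation}
It vanishes near the corresponding small triangles at all other corners.

{\bf Step 1.}\quad We choose disjoint chords. At a corner $p$, the tangent planes of $S$ and of $\pl C$ meet in a line $\ell_p$. Let $e$ be a small affine function vanishing at $p$, and replace $u$ by $u+\hat e$. The Hessian is unchanged near all corners, so $S$ remains admissible by compactness and Lemma \ref{l41}. In this way $\ell_p$ can be turned into any nearby tangent line of $\pl C$ at $p$, while the other lines stay fixed.

Let $p'$ be another corner. By strict convexity, $\ell_{p'}$ meets the tangent plane of $\pl C$ at $p$ in at most one point, and this point is not $p$. So at most one tangent line at $p$ meets $\ell_{p'}$. Treating the corners in turn, we make the lines $\ell_p$ pairwise disjoint. Let $p_\pm$ be the two points of $\ell_p\cap\pl C'$.

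{\bf Step 2.}\quad We flatten the corners. The projection of $\ell_p$ meets the wedge at $p$ only in its vertex. Choose affine coordinates in which this line is $\eta=0$ and the wedge is $W$. Then $p_\pm$ project to points $(\xi_\pm,0)$, labelled so that $\xi_-<0<\xi_+$.

Let $m$ be the order of the tip. By Lemmas \ref{l31} and \ref{l41} we may assume that $u-a=\pm P_m$ near $p$. We treat the sign $+$. For the other sign, all functions added to $a$ or $u$ on account of this corner are multiplied by $-1$. Apply the chart (\ref{chart}) to $u-a$, so that
$$\zeta=t(u-a)=t^{-m}\psi_m(s)\quad\text{near}\quad\Delta=W\cap\{\eta\le1/t_1\},$$
where $t_1$ is large.

The tangent line of $t^{-m}$ at $t_1$ reaches zero no later than $2t_1$. Hence there is a smooth function $A$ on $[t_1,\infty)$, equal to $t^{-m}$ near $t_1$, such that
$$A>0,\quad A'<0,\quad A''>0\quad\text{on }[t_1,3t_1),\qquad A=0\quad\text{on }[3t_1,\infty).$$
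Replace $\zeta$ by $A(t)\psi_m(s)$ on $\Delta$, and do the same at every corner. The height changes by $O(r^2)$, uniformly in $t_1$. By Lemma \ref{l41}, for large $t_1$ the resulting set $S^0$ is inscribed in $C$. Near each corner it is a flat wedge in the tangent plane. By (\ref{psi}), its curvature is negative outside the flat triangles $t\ge3t_1$.

{\bf Step 3.}\quad We attach flat regions. Take $Y$ and $u_Y$ from Proposition \ref{p31}. For $T>3t_1$, the translation $t\mapsto t+T$ in the chart (\ref{chart}) is the projective map
\begin{equation}\label{ela}
(\xi,\eta)\longmapsto\frac{(\xi,\eta)}{1+T\eta}.
\end{equation}
It fixes $(\xi_\pm,0)$ and preserves the conditions $k\ge0$ and $k>0$. Let $Y_p$ be the closure of the image of $Y$, lifted to the tangent plane at $p$. Cut off the triangle $\eta<1/T$ from $S^0$ and attach $Y_p$ along the segment $c_p=\{t=T,\ |s|\le1\}$. As $Y$ agrees with $W$ for large $\eta$, the two parts fit smoothly. Let $S^1$ be the result of doing this at every corner.

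By Proposition \ref{p31}(i), $Y_p$ lies in the trapezoid spanned by $c_p$, $p_-$ and $p_+$. This trapezoid lies in $\inte C'$ except for $p_\pm$, and it converges to the chord $[p_-,p_+]$ as $T\to\infty$. The chords are pairwise disjoint, and the chord through $p$ meets $S^0$ only at $p$.

Fix a small ball about $p$ in which $S^0$ is the flat wedge. Inside this ball, $Y_p$ lies in $\eta\le1/T$ and the retained part of $S^0$ lies in $\eta\ge1/T$, so they meet only along $c_p$. Outside the ball they are disjoint for large $T$. Thus $S^1$ is embedded and inscribed in $C'$ when $T$ is large. We fix such a $T$.

{\bf Step 4.}\quad We restore negative curvature. Let $Z(t,s)=tu_Y$. By Proposition \ref{p31} there is $t_0>0$ such that, for $0<t\le t_0$, the region $Y$ is given by $|s|\le1$ and
$$Z=t^{-m}\psi_m(s)+E(t,s),\qquad E=c_0ts+\text{an affine function of }(t,s).$$
Decrease $t_0$ so that $mt_0^{-m-1}>|c_0|$.

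Extend $(t-T)^{-m}$ from $[T+t_0/2,T+t_0]$ to the left as a smooth function with positive second derivative. Then cut it off between $t_1$ and $2t_1$. This gives a smooth function $B$ on $[t_1,T+t_0]$ which vanishes near $t_1$ and satisfies
\begin{equation}\label{B}
B>0,\qquad B'<-|c_0|,\qquad B''>0\qquad\text{on }[2t_1,T+t_0].
\end{equation}
The function $e=E(t-T,s)/t$ equals $c_0\xi/\eta$ plus an affine function of $(\xi,\eta)$. It is affine along both edges, so it has an extension $\hat e$ as in (\ref{ext}). Define $v_p$ on $S^1$ by
$$v_p=\begin{cases}
\hat e&\text{outside }\Delta\cup Y_p,\\
t^{-1}\big(B(t)\psi_m(s)+E(t-T,s)\big)&\text{for }t_1\le t\le T+t_0,\ |s|\le1,\\
t^{-1}Z(t-T,s)&\text{on }Y_p\text{ for }t\ge T+t_0/2.
\end{cases}$$
Here $\hat e$ is taken to be zero on the discs attached at the other corners. The three formulas fit together smoothly.

Near $p_\pm$, the function $v_p$ is $u_Y/(1+T\eta)$ transported by (\ref{ela}). This operation is smooth near the corners and preserves wedges and affine functions. Hence $v_p$ has tips of orders $m$ and $2$ at $p_-$ and $p_+$, and it vanishes at these points.

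Let $S'$ be obtained by adding $\delta\sum_pv_p$ to the height of $S^1$, with $\delta>0$. For small $\delta$ it is inscribed in $C'$, by Lemma \ref{l41}. Its boundary is asymptotic. This follows from (\ref{ext}), from Proposition \ref{p31}(iii), and from the fact that the new $\zeta$ is affine in $t$ along $s=\pm1$ in the middle strip. We check the curvature on three sets.

On $Y_p\cap\{t\ge T+t_0/2\}$ we have $\zeta=\delta Z(t-T,s)$. The curvature is negative there, away from the corners.

On the strip $2t_1\le t\le T+t_0$ we have, with $A_\delta=A+\delta B$,
$$\zeta_{tt}\zeta_{ss}-\zeta_{ts}^2=A_\delta A_\delta''\,\psi_m\psi_m''-(A_\delta'\psi_m'+\delta c_0)^2.$$
By (\ref{B}), $A_\delta A_\delta''>0$ and $|A_\delta'|>\delta|c_0|$. By (\ref{psi}), the right hand side is negative for every $\delta>0$.

The rest of $S^1$ lies in a compact set without corners on which $S^1$ has negative curvature. This persists for small $\delta$.

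Thus $S'$ is admissible for $C'$. The estimates by $\eps$ hold if the changes in Steps 1 and 2 are small, $T$ is large, and $\delta$ is small. The last assertion follows from Proposition \ref{p31}(ii), since $k$ does not depend on the height.\qed

{\bf Proof of Theorem \ref{t41}.}\quad Consider the graph (\ref{X}). Near each corner the edges are straight asymptotic lines and $u$ is quadratic, so the corner is a tip of order $1$. Each side has $k>0$ at the points where $g''(\xi)\ne0$.

Since $g(\xi)\ge\xi$ on $[0,1]$, we have $X\subset\{|\xi|+|\eta|\le1\}$. Also $|u|\le f(1)$, with equality at the corners. So the graph is admissible for the ball of radius $(1+f(1)^2)^{1/2}$ about the origin. A dilation and a translation turn it into a disc $S_0$ admissible for $C_0$.

Given $S_n$ admissible for $C_n$, let $\mathcal P_n$ be its set of corners. Obtain $S_{n+1}$ from Lemma \ref{l42} with $C'=C_{n+1}$ and $\eps<\eps_n$, and call the attached discs those of generation $n$. For $n\ge1$, the last assertion of that lemma allows us to take $V$ inside the discs of generation $n-1$, away from the arcs along which they were attached. Thus every disc is altered only once after its creation, and the arcs $c_p$ never move again.

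A chord tangent to $C_n$ misses $C_{n-1}$. By taking $\eps$ small at every step we can therefore ensure that, for $n\ge1$, the discs of generation $n$ miss $C_{n-1}$, also after their one alteration.

Let $S$ be the union of all the discs in their final, truncated form. Any finite number of them lie in a common $S_n$, and only finitely many meet a given $C_n$. Hence $S$ is an embedded characteristic sheet without corners, closed in $U$. Properties (i) and (ii) hold by construction. The arcs $c_p$ divide $\pl S$ into compact arcs, each containing a point with $k>0$. This gives (iii).\qed

\section{Proofs of the Theorems in Section 1}

{\bf Proof of Theorem \ref{t3}.}\quad Apply Proposition \ref{p21} and then Proposition \ref{p22}, each with $\eps/2$.\qed

{\bf Proof of Theorem \ref{t1}.}\quad Apply Theorem \ref{t3} to the sheet of Theorem \ref{t41}. The double of each arc $c_p$, $p\in\mathcal P_n$, is a circle $\hat c_p\subset\Sigma$. We take $\Sigma$ so close to $S$ that $\hat c_p$ lies within $\eps_n$ of $p$.

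These circles cut $\Sigma$ into a central sphere with four holes and infinitely many pairs of pants, joined along a tree which branches at every vertex. So $\Sigma$ has genus zero and its space of ends is a Cantor set. By the classification of noncompact surfaces \cite{Ri}, it is homeomorphic to the complement of any Cantor set in the sphere.

Consider a divergent path in $\Sigma$. We may assume that it starts in the central piece. For every $n$ it must meet, in this order, circles $\hat c_{p_0},\dots,\hat c_{p_n}$, where $p_{i+1}$ is a successor of $p_i$. Its length is therefore at least
$$\sum_{i=0}^{n-1}(h_i-\eps_i-\eps_{i+1})\ge\frac12\sum_{i=0}^{n-1}h_i.$$
By (\ref{bodies}) the length is infinite, and $\Sigma$ is complete.

Finally, give $\Sigma$ a compatible real analytic structure. In the strong $C^2$ topology on smooth maps $\Sigma\to U$, the analytic maps are dense, while the embeddings and the proper maps form open sets \cite[Chapter 2]{Hi}. Negative curvature is also an open condition. So is the condition that the induced metric exceed half of the original one, which implies completeness. A sufficiently close analytic approximation thus has all the required properties.\qed

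Theorem \ref{t2} will follow from two lemmas on coverings. We call a connected covering $\pi:M\to\Sigma$ {\it split} if there is a homomorphism from $G=\pi_1(\Sigma)$ onto $H=\pi_*\pi_1(M)$ which is the identity on $H$.

\begin{lem}\label{l51}
Let $\Sigma$ be the surface of Theorem $\ref{t1}$ in the unit ball, and let $\pi:M\to\Sigma$ be a split covering. Then $M$ has a complete smooth embedding into the ball with $\kappa<0$.
\end{lem}

{\bf Proof.}\quad We first order the fibers. The group $G$ is free, so it has a total order invariant under both left and right multiplication \cite{CR}. Let $\varrho:G\to H$ be the given homomorphism. The fiber over the base point is the set of cosets $Hg$, and $Hg\mapsto\varrho(g)^{-1}g$ is a well defined injection of this set into $G$. Order the fiber by means of it. Lifting a loop $g'$ acts on the image by $x\mapsto\varrho(g')^{-1}xg'$, which preserves the order. Hence all fibers receive total orders which are preserved by path lifting.

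Let $\vec n$ be a unit normal of $\Sigma$ and $D$ its connection. There is a positive continuous function $\eps$ on $\Sigma$ with the following two properties. The map $(q,r)\mapsto q+r\vec n(q)$ embeds $\{|r|<\eps(q)\}$ in the ball. The normal graph of any locally defined function $\varphi$ with $|\varphi|+|D\varphi|+|D^2\varphi|<\eps$ has $\kappa<0$, and its metric is at least half that of $\Sigma$.

Take a locally finite partition of unity on $\Sigma$ with compact supports in evenly covered discs. Enumerate all lifts of its members to single sheets of the covering as $\tilde\chi_1,\tilde\chi_2,\dots$, and let $\chi_j$ be the function of which $\tilde\chi_j$ is a lift. Choose $\delta_j>0$ so small that $\sum_j\delta_j\|\chi_j\|_{C^l}<\infty$ for every $l$, and
$$\sum_j\delta_j\big(|\chi_j|+|D\chi_j|+|D^2\chi_j|\big)<\eps\quad\text{on }\Sigma.$$
Define functions on $M$ by
$$\theta=\sum_j\delta_j\tilde\chi_j>0,\qquad\varphi(y)=\tfrac12\theta(y)+\sum_{y'<y}\theta(y'),$$
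where $y'$ runs over the fiber of $y$. Over an evenly covered disc the order of the sheets is constant. So $\varphi$ is smooth and $|\varphi|+|D\varphi|+|D^2\varphi|<\eps\circ\pi$. Consequently
$$\Phi(y)=\pi(y)+\varphi(y)\,\vec n(\pi(y))$$
is an immersion into the ball with $\kappa<0$. It is complete, because a covering of a complete surface is complete.

If $y'\ne y$ lie in one fiber, then $|\varphi(y')-\varphi(y)|\ge\theta(y)/2$. Hence $\Phi$ is injective. Moreover, for every open set $O\subset M$, the open set
$$\{\,\pi(y)+r\vec n(\pi(y))\,|\,y\in O,\ |r-\varphi(y)|<\theta(y)/2\,\}$$
meets $\Phi(M)$ exactly in $\Phi(O)$. So $\Phi$ is a homeomorphism onto its image.\qed

\begin{lem}\label{l52}
Every connected noncompact orientable surface $M$ without boundary is diffeomorphic to a split covering of the complement of a Cantor set in the sphere.
\end{lem}

{\bf Proof.}\quad For the plane we take the universal covering, so assume that $M$ is not simply connected. It is classical that $M$ is homeomorphic to the interior of a thickened locally finite graph. This is an oriented surface $N$ made of discs joined by bands, with finitely many bands at each disc.

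Construct a proper, orientation preserving immersion $\iota:N\to\R^2$ as follows. Place the $i$th disc near the point $(i,0)$. Draw a band joining the discs with indices $i\le i'$ as a thin strip in the half plane $\xi>i-1$, meeting the discs only at its ends. Arrange that the strips overlap only in disjoint squares where two branches cross. These crossings are locally finite, and $N'=\iota(N)$ is a closed connected subsurface of the plane.

Each component of $\R^2\setminus N'$ is bounded by a single circle or a single proper line. Its closure is a disc, the exterior of a disc, or a half plane. Let $K\subset\R^2\setminus N'$ be an unbounded, locally finite union of Cantor sets which meets every bounded component. Then $K\cup\{\infty\}$ is a Cantor set in the sphere, and $\Sigma'=\R^2\setminus K$ retracts onto $N'$.

Up to homotopy, $N'$ arises from $N$ by identifying one pair of points for each crossing. Therefore
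\begin{equation}\label{free}
\pi_1(N')=\pi_1(N)*\mathbb F,
\end{equation}
where $\mathbb F$ is free with one generator for each crossing. It follows that $\pi_1(N)$ injects into $\pi_1(\Sigma')$, and that the covering $\hat M\to\Sigma'$ associated with its image is split.

The immersion $\iota$ lifts to a proper map $N\to\hat M$ which induces an isomorphism of fundamental groups. The lift is injective: if it identified the two points over a crossing, then the corresponding generator of $\mathbb F$ would lie in $\pi_1(N)$, contrary to (\ref{free}). So we may regard $N$ as a closed subsurface of $\hat M$.

Let $O$ be the closure of a component of $\hat M\setminus N$. It has only one boundary curve $c$. Otherwise some loop would cross a boundary curve of $N$ exactly once, and this loop could not be deformed into $N$. Since $N$ is not a disc, $\pi_1(c)$ injects into $\pi_1(N)=\pi_1(\hat M)$. Van Kampen's theorem now gives $\pi_1(O)=\pi_1(c)$. Hence $O$ is a half plane if $c$ is a line, and a half open annulus if $c$ is a circle.

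Thus $\hat M$ is $N$ with an open collar added, and it is homeomorphic to $M$. Homeomorphic surfaces are diffeomorphic, so the lemma follows.\qed

{\bf Proof of Theorem \ref{t2}.}\quad By Theorem \ref{t1} and Lemma \ref{l52}, the given surface is diffeomorphic to a split covering of $\Sigma$. Lemma \ref{l51} provides a complete smooth embedding into the ball with $\kappa<0$. It can be made real analytic by the approximation used in the proof of Theorem \ref{t1}.\qed

\end{document}
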